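# The higher-order Alexander degrees of a knot converge to a genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cochran proved that the degrees of the higher-order Alexander polynomials of a nontrivial knot satisfy $\delta_0\le\delta_1+1\le\delta_2+1\le\dots\le 2g$. We replace the genus $g$ by a smaller geometric invariant, the genus modulo curves that lie in every term of the derived series. We prove that the improved inequality is an equality for all large $n$, for every knot with nontrivial Alexander polynomial. Along the way we show that the intersection of the derived series of a knot group is perfect.

## 1. Introduction

Let $K\subset S^3$ be a knot with exterior $X$, group $G$, meridian $\mu$ and longitude $\ell$. Let $X_\infty$ be the infinite cyclic cover. Write $G^{(n)}$ for the derived series, $G'=G^{(1)}$, and $G^{(\omega)}=\bigcap_n G^{(n)}$. Let $\mathbb K_n$ be the Ore field of fractions of $\mathbb Q[G'/G^{(n+1)}]$. Cochran's invariants are
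$$\delta_n(K)=\dim_{\mathbb K_n}H_1(X_\infty;\mathbb K_n).$$

### Previous results

Cochran [Co, Theorems 5.4 and 7.1] proved that a nontrivial knot satisfies
$$\delta_0\le\delta_1+1\le\delta_2+1\le\dots\le 2g(K).\tag{1}$$
Harvey [Ha1, Ha2] and Friedl [Fr] extended (1) to other 3-manifolds and coefficient systems. Friedl and Kim [FK] proved that the jumps are even when the Alexander polynomial $\Delta_K$ is not $1$, and described the sequences that occur.

Friedl and Lück [FL] interpreted these degrees as $L^2$-Euler characteristics. They proved that the analogous invariant of the universal cover is $b_1^{(2)}(G')=2g(K)-1$. They also showed that suitable elementary amenable quotients, which in general are not solvable, detect the genus. Sánchez-Peralta [SP] used this approach to prove that the genus does not increase under epimorphisms of knot groups. Jaikin-Zapirain, Kudlinska and Sánchez-Peralta [JKS] identified the $L^2$-invariant with a splitting complexity for torsion-free virtually (finitely generated free)-by-cyclic groups.

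These results do not determine the value at which the sequence (1) stabilises. This value can be arbitrarily far below $2g(K)$.

### New results

For a normal subgroup $H\le G$, define
$$g(K;H)=\min\{\operatorname{genus}(\Sigma)-k\}.$$
The minimum is over all Seifert surfaces $\Sigma$ for $K$ and all systems of $k\ge0$ disjoint simple closed curves in $\Sigma$ that have connected complement and represent elements of $H$. Put
$$g_n(K)=g(K;G^{(n+2)}),\qquad g_\omega(K)=g(K;G^{(\omega)}).$$
Clearly $g_1\le g_2\le\dots\le g_\omega\le g$.

**Theorem A.** *Let $K$ be a knot with $\Delta_K\neq1$.*

1. *For every $n\ge1$, we have $\delta_n(K)+1\le 2g_n(K)\le 2g_\omega(K)\le 2g(K)$.*
2. *For all sufficiently large $n$,*
$$\delta_n(K)+1=2g_n(K)=2g_\omega(K).$$
3. *The number $g_\omega(K)$ is the commutator length of $\ell$ in $G'/G^{(\omega)}$.*

If $\Delta_K=1$, then $G^{(\omega)}=G'$, and $g_\omega$ and all the $\delta_n$ vanish. So the limit of Cochran's sequence is determined for every knot. The proof gives no bound on how large $n$ must be.

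The difference $g-g_\omega$ is unbounded. Let $K$ be the connected sum of a trefoil and a knot $K_0$ with $\Delta_{K_0}=1$. Every curve on a Seifert surface for $K_0$ lies in a perfect subgroup of $G$. Hence $g_\omega(K)=1$, while $g(K)=1+g(K_0)$.

The first step in the proof is of independent interest.

**Theorem B.** *Let $G$ be the fundamental group of a finite connected 2-complex with $H_2=0$ and torsion-free $H_1$, for example a knot group. Then $G^{(\omega)}$ is perfect.*

For one-relator groups this is due to Linton [Li].

**Corollary C.** *Let $\Delta_K\ne1$. Then $\delta_n(K)+1=2g(K)$ for large $n$ if and only if $g_\omega(K)=g(K)$. These conditions hold whenever $G$ has no nontrivial perfect subgroup.*

### Method

Put $\Gamma=G/G^{(\omega)}$. We do not know whether $\Gamma$ is a 3-manifold group, or even finitely presented, so the virtual fibring theorems behind [FL] and [JKS] are not available. Instead, Theorem B shows that $\Gamma$ acts on an acyclic 3-manifold (§2). We identify $\lim\delta_n$ with an $L^2$-Betti number (§3). We then realise this number by a finitely generated subgroup, and extract a surface from that subgroup using a theorem of Kapovich and Kleiner (§§4–6). Finally we pass to an embedded Seifert surface (§7).

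Modules are left modules unless stated otherwise. Coefficient modules for homology are right modules, and boundary matrices act on row vectors.

## 2. Proof of Theorem B

Let $G$ be as in Theorem B, and put $\Gamma=G/G^{(\omega)}$. By Strebel [St], the abelian groups $A_m=\Gamma^{(m)}/\Gamma^{(m+1)}$ are torsion-free. Hence $\mathbb Q[\Gamma^{(m)}/\Gamma^{(n)}]$ is an Ore domain for $n>m$. A square matrix over this ring with nonsingular augmentation is invertible over its Ore field $\mathcal O_{m,n}$. See [Co, Propositions 3.2 and 3.4].

Fix a nonprincipal ultrafilter on $\mathbb N$; "almost all" refers to it. Let $\mathcal O_m$ be the ultraproduct over $n$ of the $\mathcal O_{m,n}$. This division ring contains $\mathbb Q\Gamma^{(m)}$. Let $D_m\subset\mathcal O_m$ be the division subring generated by $\mathbb Q\Gamma^{(m)}$, and put $D=D_0$. The group $\Gamma$ acts on all these rings by conjugation.

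Choose lifts $\bar a\in\Gamma^{(m)}$ of the elements $a\in A_m$. Clearing denominators shows that they are linearly independent over each $\mathcal O_{m+1,n}$, and hence over $\mathcal O_{m+1}$. They therefore span crossed products
$$D_{m+1}*A_m\ \subset\ \mathcal O_{m+1}*A_m\ \subset\ \mathcal O_m .$$
Both crossed products are Ore domains, and $D_m$ is the Ore field of the first. For each group order $<$ on $A_m$, an element $c\in D_m$ thus has a Malcev–Neumann expansion
$$e_<(c)=\sum_a c_a\bar a,\qquad c_a\in D_{m+1},$$
with well-ordered support.

For ordinals $\alpha$, define subsets $W^m_\alpha\subset D_m$ simultaneously for all $m$. Put $W_0^m=\mathbb Q\Gamma^{(m)}$. For $\alpha>0$, let $W^m_\alpha$ consist of those $c$ such that, for every order $<$, all coefficients of $e_<(c)$ lie in $\bigcup_{\beta<\alpha}W_\beta^{m+1}$. The next lemma is an induction principle in the spirit of Hughes [Hu].

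**Lemma 2.1.** $D_m=\bigcup_\alpha W_\alpha^m$.

*Proof.* By induction on $\alpha$, the $W_\alpha^m$ form an increasing chain of $\Gamma$-invariant subrings. Here we use that each coefficient of a product of series is a finite sum, and that conjugation permutes the orders on $A_m$.

Let $W^m$ be the union of this chain. Since $D_{m+1}$ is a set, the chain $W^{m+1}_\alpha$ is eventually constant. So $c\in W^m$ if and only if all coefficients of all expansions of $c$ lie in $W^{m+1}$. Inverting by a geometric series now gives:

$(*)$ If $0\ne c\in W^m$ and the leading coefficient of every expansion of $c$ is invertible in $W^{m+1}$, then $c^{-1}\in W^m$.

We show by induction on $\alpha$, for all $m$ at once, that every nonzero $c\in W_\alpha^m$ is invertible in $W^m$. For $\alpha>0$ this follows from $(*)$.

For $\alpha=0$, induct on the least $j$ such that the support of $c$ injects into $\Gamma^{(m)}/\Gamma^{(m+j)}$. If $j=0$, then $c$ is a scalar multiple of a group element. If $j>0$, each nonzero coefficient of $c$ lies in $W_0^{m+1}$ and has a smaller value of $j$, so $(*)$ applies.

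Thus $W^m$ is a division ring, and it equals $D_m$. ∎

**Proposition 2.2.** *Suppose $c\in D_m$ is represented by a sequence $(c_n)$ with $c_n\in\mathbb Q[\Gamma^{(m)}/\Gamma^{(n)}]$. Then $c\in\mathbb Q\Gamma^{(m)}$.*

*Proof.* Let $0\neq c\in W_\alpha^m$. We induct on $\alpha$, for all $m$ at once. The case $\alpha=0$ is trivial.

Write $uc=v$ with nonzero $u,v\in D_{m+1}*A_m$. For almost all $n$ we have $u_nc_n=v_n$ in $\mathcal O_{m+1,n}*A_m$, and $u_n,v_n$ have the same supports in $A_m$ as $u,v$. These supports generate a subgroup $\mathbb Z^r\le A_m$.

The crossed product is a domain, so decomposing $c_n$ along cosets shows that $c_n$ is supported in $\mathbb Z^r$. The highest and lowest degrees in each coordinate add under multiplication. Hence almost all $c_n$ are supported in one finite box in $\mathbb Z^r$.

It follows that $c$ is a finite sum $\sum c_a\bar a$, where each $c_a\in\mathcal O_{m+1}$ is represented by a sequence in the rings $\mathbb Q[\Gamma^{(m+1)}/\Gamma^{(n)}]$. This sum and $e_<(c)$ both solve $ux=v$ in the Malcev–Neumann division ring over $\mathcal O_{m+1}$, so they agree. Thus each $c_a$ lies in some $W^{m+1}_\beta$ with $\beta<\alpha$. By induction $c_a\in\mathbb Q\Gamma^{(m+1)}$. ∎

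*Proof of Theorem B.* Let $J$ be the matrix of the second boundary map of the universal cover of the 2-complex. Since $H_2=0$, some of its columns form a square matrix $J_0$ with nonsingular augmentation. The matrix $J_0$ is invertible over every $\mathcal O_{0,n}$. It is therefore invertible over $\mathcal O_0$, and hence over $D$.

Let $y$ be the 1-cycle in the $\Gamma$-cover defined by an element $w\in G^{(\omega)}$. Let $y_0$ consist of its coordinates in the chosen columns. Since $w\in G^{(n+1)}$, the image of $y$ in the $G/G^{(n)}$-cover is a boundary $c_nJ$, where $c_n$ is a vector over $\mathbb Z[G/G^{(n)}]$.

The sequence $(c_n)$ represents the vector $c=y_0J_0^{-1}$, whose entries lie in $D$. By Proposition 2.2, they lie in $\mathbb Q\Gamma$. Every finite subset of $\Gamma$ injects into $G/G^{(n)}$ for large $n$. Hence $c$ has integer coefficients and $cJ=y$. So the first homology of the $\Gamma$-cover, which is the abelianisation of $G^{(\omega)}$, vanishes. ∎

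## 3. The limit and the improved upper bound

From now on $K$ is a knot with $\Delta_K\ne1$. Put
$$\Gamma=G/G^{(\omega)},\qquad N=G'/G^{(\omega)}.$$
The exterior $X$ is homotopy equivalent to a 2-complex with one vertex, $r+1$ edges and $r$ faces. We keep the notation $J,J_0,D$ from §2.

Theorem B and the injectivity of $J_0$ show that **the $\Gamma$-cover $X_\Gamma$ is acyclic**. Hence $\operatorname{cd}\Gamma\le2$, and $H_*(X_\infty;V)=H_*(N;V)$ for every $N$-module $V$. In particular $H_2(N;\mathbb Z)=H_2(X_\infty;\mathbb Z)=0$.

By [Co, Proposition 12.5], $\ell\notin G^{(3)}$. Since $\Gamma$ is torsion-free, $\langle\mu,\ell\rangle\cong\mathbb Z^2$ embeds in $\Gamma$.

For $H\le\Gamma$ write
$$b(H)=\dim_D H_1(H;D),\qquad\text{and put}\qquad \delta=b(N).$$
Note that $H_0(H;D)=0$ if $H\ne1$. For $H\le N$ we can also compute $b(H)$ with coefficients in $D_1$ or $\mathcal O_1$, because extensions of division rings preserve dimension.

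**Lemma 3.1.** *We have $\delta_n=\delta$ for all large $n$.*

*Proof.* Let $\mathbb K$ be $\mathcal O_1$ or $\mathcal O_{1,n}=\mathbb K_{n-1}$. Let $\mathbb K[t^{\pm1}]$ be the skew Laurent polynomial ring with $t=\mu$, a principal ideal domain. Over this ring $J$ has rank $r$, and the first boundary map has rank $1$. So $H_1(X_\infty;\mathbb K)$ is the torsion submodule of $\operatorname{coker}J$. Its $\mathbb K$-dimension is the sum of the degrees of the nonzero entries in a diagonal form of $J$.

Diagonalise $J$ over $\mathcal O_1[t^{\pm1}]$. This involves finitely many identities between Laurent polynomials. For almost all $n$ it therefore gives a diagonalisation over $\mathcal O_{1,n}[t^{\pm1}]$ with the same degrees. Thus $\delta_n=\delta$ for infinitely many $n$. Now apply the monotonicity in (1). ∎

Let $z$ be the generator of $H_2(X_\infty,\partial X_\infty;\mathbb Z)\cong\mathbb Z$ with boundary $\ell$. Every compact oriented surface mapped into $X_\infty$ with boundary $\ell$ represents $z$. We need a twisted form of Milnor duality [Mi].

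**Lemma 3.2.** *For $\mathbb K=\mathbb K_n$ or $D_1$, the map*
$$\cap\, z\colon H^1(X_\infty,\partial X_\infty;\mathbb K)\to H_1(X_\infty;\mathbb K)$$
*is onto.*

*Proof.* The chain complex of $X$ is acyclic over both division rings $\mathbb K((t))$ and $\mathbb K((t^{-1}))$. So every 1-cycle $y$ in $X_\infty$ can be written as $y=\partial x_+=\partial x_-$, where $x_+$ and $x_-$ are locally finite chains supported in opposite half-spaces.

By Poincaré duality, the locally finite cycle $x_+-x_-$ represents $u\cap[X_\infty]$ for some $u\in H^1(X_\infty,\partial X_\infty;\mathbb K)$. Let $\xi\in H^1_c(X_\infty;\mathbb Z)$ be the coboundary of the indicator function of a half-space. Then $\xi\cap[x_+-x_-]=\pm[y]$ and $\xi\cap[X_\infty]=\pm z$. Hence $[y]=\pm u\cap z$. ∎

**Proposition 3.3.**

(a) *For $n\ge1$ we have $\delta_n+1\le2g_n$.*

(b) *If $H\le N$ and $\ell\in[H,H]$, then $b(H)\ge\delta$.*

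*Proof.* (a) Take a Seifert surface and curves realising $g_n$, and lift them to $X_\infty$. Form $X'$ by attaching 2-cells to $X_\infty$ along the curves. The curves are null-homologous in the cover with group $G^{(n+1)}$. So the coefficient system $\mathbb K_n$ extends to $X'$, and the two groups in Lemma 3.2 are unchanged.

Surgery on the curves gives a map $h\colon S\to X'$, where $S$ has genus $g_n$ and one boundary component, and $h_*[S]$ is the image of $z$. By Lemma 3.2 and the formula $u\cap h_*[S]=h_*(h^*u\cap[S])$, the map $H_1(S;\mathbb K_n)\to H_1(X';\mathbb K_n)$ is onto.

The homomorphism $\pi_1S\to G'/G^{(n+1)}$ is nontrivial, since otherwise $\ell\in G^{(n+2)}\le G^{(3)}$. Hence $H_0(S;\mathbb K_n)=0$, and
$$\delta_n\le\dim H_1(S;\mathbb K_n)=-\chi(S)=2g_n-1.$$

(b) Since $G^{(\omega)}$ is perfect, $\ell$ is a product of commutators in the preimage of $H$ in $G'$. This gives a surface $S\to X_\infty$ with boundary $\ell$. As in (a), the map $H_1(S;D_1)\to H_1(N;D_1)$ is onto. It factors through $H_1(H;D_1)$. ∎

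This proves Theorem A(1). It remains to construct a surface attaining the bound.

## 4. Modules over $\mathbb Q\Gamma$

Put $R=\mathbb Q\Gamma$. For an $R$-module $M$, let $\beta_i(M)=\dim_D\operatorname{Tor}_i^R(D,M)$.

The group $\Gamma$ is residually (locally indicable and amenable). By Jaikin-Zapirain [J1, Theorem 1.2 and Corollary 1.3], $R$ has a Hughes-free division ring of fractions. This division ring is universal, and its matrix rank function is the limit of those of the $\mathcal O_{0,n}$. A division ring of fractions is determined by its rank function [Cn, Chapter 7], so it is our $D$. We use three consequences.

**(F1) Universality** [J1]. For every homomorphism from $R$ to a division ring $D'$ and every finitely presented module $M$, we have $\beta_0(M)\le\dim_{D'}(D'\otimes_RM)$.

**(F2) Von Neumann rank** [JLA]. Rank over $D$ equals von Neumann rank. Thus, for finitely presented $M$, we have $\beta_0(M)=0$ if and only if $\operatorname{Hom}_R(M,\ell^2\Gamma)=0$.

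**(F3) Series** (Gräter [Gr]). Fix a Conradian right order on $\Gamma$, for instance a lexicographic order built from orders on the $A_m$. Let $\Omega$ be the space of formal series $\sum_{g\in\Gamma}a_gg$ with $a_g\in\mathbb Q$ and well-ordered support. Then the right $R$-module structure on $\Omega$ extends to a $D$-module structure.

The proof of the next lemma follows the method of Jaikin-Zapirain and Linton [JL].

**Lemma 4.1.**

(a) *$\operatorname{Tor}^R_i(D,M)=0$ for all $M$ and all $i\ge2$.*

(b) *The ring $R$ is left coherent.*

(c) *Every nontrivial finitely generated subgroup $H\le\Gamma$ is of type FP, and $\chi(H)=-b(H)$.*

*Proof.* (a) The complex $C_*(X_\Gamma;\mathbb Q)\otimes_{\mathbb Q}M$, formed using the 2-complex and the diagonal action, is a free resolution of $M$ of length $2$. So it suffices to show that $J_0$ acts injectively on $(D\otimes_{\mathbb Q}M)^r$, where $(d\otimes x)g=dg\otimes g^{-1}x$.

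By (F3), $D$ embeds in $\Omega$ as a right module. The map
$$\Omega\otimes_{\mathbb Q}M\to\prod_{\lambda\in\operatorname{Hom}_{\mathbb Q}(M,\mathbb Q)}\Omega,\qquad \Big(\sum a_gg\Big)\otimes x\mapsto\Big(\sum a_g\lambda(gx)\,g\Big)_\lambda$$
is equivariant. It is injective, as one sees by inspecting the coefficient of each $g$. Since $J_0$ acts invertibly on $\Omega^r$, the claim follows.

For (b) and (c), observe that a projective module $P$ over a subring of $D$ is finitely generated if $D\otimes P$ has finite dimension. Indeed, write $P$ as a summand of a free module. Then $D\otimes P$, and hence $P$, involves only finitely many coordinates. So $P$ is a retract of a finitely generated free module.

(b) Let $I$ be a finitely generated left ideal, and take an exact sequence $0\to P\to R^k\to I\to0$. The resolution in (a) shows that $R$ has global dimension at most $2$, so $P$ is projective. Moreover $\operatorname{Tor}_1(D,I)=\operatorname{Tor}_2(D,R/I)=0$. Hence $D\otimes P$ embeds in $D^k$, and $P$ is finitely generated.

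(c) Since $\operatorname{cd}H\le2$, there is a projective resolution $0\to P\to(\mathbb ZH)^k\to\mathbb ZH\to\mathbb Z\to0$. By (a),
$$H_2(H;D)=\operatorname{Tor}_2^R(D,\mathbb Q[\Gamma/H])=0.$$
So $D\otimes P$ embeds in $D^k$, and $P$ is finitely generated.

Apply (F1), for the augmentation $R\to\mathbb Q$, to the projective module $R\otimes_{\mathbb ZH}P$ and to a complementary summand. This gives $\dim_DD\otimes P=\dim_{\mathbb Q}\mathbb Q\otimes P$. Hence $\chi(H)$ can be computed with coefficients in $D$, and it equals $-b(H)$. ∎

**Lemma 4.2.** *Every finitely presented $R$-module $M$ has a finitely presented submodule $T$ with $\beta_0(T)=0$ and $\beta_1(T)=\beta_1(M)$.*

*Proof.* By Lemma 4.1, finitely presented modules form an abelian category on which $\chi=\beta_0-\beta_1$ is finite and additive. Define
$$d(M)=\max\{\chi(M'):M'\text{ is a finitely presented quotient of }M\}.$$
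This is an integer with $0\le d(M)\le\beta_0(M)$, and $d(R)=1$.

If $M_1\to M_2\to M_3\to0$ is exact, then
$$d(M_3)\le d(M_2)\le d(M_1)+d(M_3).$$
The second inequality holds because every finitely presented quotient of $M_2$ is an extension of such quotients of $M_1$ and $M_3$. Taking direct sums of quotients then shows that $d$ is additive on direct sums.

Thus $d$ is an integer-valued Sylvester module rank function. Malcolmson's theorem [Ma] says that every such function has the form $\dim_{D'}(D'\otimes_R-)$ for some homomorphism from $R$ to a division ring $D'$. By (F1), $d\ge\beta_0$. Hence $d=\beta_0$.

Choose $M'=M/T$ with $\chi(M')=\beta_0(M)$. Then $\beta_0(M')=\beta_0(M)$ and $\beta_1(M')=0$. The long exact Tor sequence and Lemma 4.1(a) give the conclusion. ∎

## 5. Making a subgroup homologically injective

The next result is a form of $L^2$-subgroup rigidity. Such results were proved for free groups in [J2], and for torsion-free virtually free-by-cyclic groups in [JKS]. Our argument uses the moments of an affine action.

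**Proposition 5.1.** *Let $1\ne C_0\le H\le\Gamma$, with $C_0$ finitely generated. There is a finitely generated subgroup $B$ with $C_0\le B\le H$ such that $H_1(B;D)\to H_1(H;D)$ is injective.*

*Proof.* We find $B$ such that $H_1(C_0;D)\to H_1(B;D)$ is onto and has the same kernel as $H_1(C_0;D)\to H_1(H;D)$. The latter kernel is finite-dimensional, and homology commutes with direct limits. So we may assume that $H$ is finitely generated.

For $C_0\le B\le H$, let
$$M_B=\ker\big(\mathbb Q[\Gamma/C_0]\to\mathbb Q[\Gamma/B]\big).$$
This module is generated by the elements $gC_0-C_0$ with $g\in B$. By coherence, it is finitely presented when $B$ is finitely generated. There is an exact sequence
$$0\to\operatorname{Tor}_1(D,M_B)\to H_1(C_0;D)\to H_1(B;D)\to D\otimes_RM_B\to0.\tag{2}$$

*Choice of $B$.* Take $T\subset M_H$ as in Lemma 4.2. Let $g_1C_0,\dots,g_sC_0$ be the cosets that occur in a finite generating set of $T$. If $T\subset M_B$, then also $T\subset M_{B^\flat}$, where $B^\flat\le B$ is generated by $C_0$ and those $g_i^{-1}g_j$ that lie in $B$. Only finitely many groups $B^\flat$ occur. So we can choose $B$ minimal subject to $T\subset M_B$, and this $B$ is finitely generated.

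The functor $\operatorname{Tor}_1(D,-)$ is left exact by Lemma 4.1(a). Hence
$$\beta_1(T)\le\beta_1(M_B)\le\beta_1(M_H)=\beta_1(T).$$
By (2), the two kernels agree. It remains to prove that $\beta_0(M_B)=0$.

*An affine action.* Suppose $\beta_0(M_B)>0$. By (F2) there is a nonzero module map $\psi\colon M_B\to\ell^2\Gamma$. For $g\in B$ put $\eta(g)=\psi(gC_0-C_0)$. Then
$$\eta(gh)=\eta(g)+g\,\eta(h).$$
So $B_1=\eta^{-1}(0)$ is a subgroup with $C_0\le B_1\lneq B$, and $\eta$ embeds $B/B_1$ in $\ell^2\Gamma$. We will show that $T\subset M_{B_1}$, contradicting minimality.

For $j\ge0$, define the linear map
$$m_j\colon\mathbb Q[B/B_1]\to\ell^2(\Gamma^j),\qquad gB_1\mapsto\eta(g)^{\otimes j}.$$
Here $m_0$ is the augmentation. Put $I_j=\bigcap_{i<j}\ker m_i$.

Expanding $(\eta(g)+g\,\eta(h))^{\otimes j}$ shows that $m_j(gx)-g\,m_j(x)$ is a linear function of $m_0(x),\dots,m_{j-1}(x)$. Therefore each $I_j$ is a $B$-submodule, and $m_j$ embeds $I_j/I_{j+1}$ equivariantly in $\ell^2(\Gamma^j)$, where $B$ acts diagonally.

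Also $\bigcap_jI_j=0$. To see this, choose a bounded functional separating the finitely many points $\eta(g)$ in the support of a given element, and use the Vandermonde determinant.

Now induce from $B$ to $\Gamma$. We have $M_B/M_{B_1}=\operatorname{Ind}I_1$ and $\bigcap_j\operatorname{Ind}I_j=0$. For $j\ge1$ there is an embedding
$$\operatorname{Ind}I_j/\operatorname{Ind}I_{j+1}\hookrightarrow\ell^2(\Gamma\times_B\Gamma^j).$$
The $\Gamma$-set $\Gamma\times_B\Gamma^j$ is free, so the right side embeds in a product of copies of $\ell^2\Gamma$.

Since $\beta_0(T)=0$, (F2) gives $\operatorname{Hom}_R(T,\ell^2\Gamma)=0$. By induction on $j$, the image of $T$ in $\operatorname{Ind}I_1$ lies in every $\operatorname{Ind}I_j$, and so it is zero. Hence $T\subset M_{B_1}$, which is the required contradiction. ∎

## 6. Finding a surface

We use the following case of a theorem of Kapovich and Kleiner [KK, Theorem 1.1].

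**Theorem (Kapovich–Kleiner).** *Let $\tilde Z$ be an acyclic triangulated 3-manifold without boundary that admits a free cocompact simplicial group action. Let $E$ be a one-ended group of type FP and cohomological dimension $2$, acting freely and simplicially on $\tilde Z$. Then:*

- *There are subgroups $S_1,\dots,S_k$ such that $(E;S_1,\dots,S_k)$ is a $PD_3$ pair.*
- *There is a connected $E$-invariant subcomplex $L\subset\tilde Z$ with $L/E$ compact, such that the stabiliser of each component of $\tilde Z-L$ is conjugate to some $S_i$, and each component of $\overline{\tilde Z-L}/E$ is one-ended.*

The $S_i$ are $PD_2$ groups, and hence closed surface groups [EM, EL]. Duality gives $\sum_i\chi(S_i)=2\chi(E)$, and each $\chi(S_i)\le0$. Since $\tilde Z$ is acyclic, $H_*(\tilde Z/H)=H_*(H)$ for every $H\le E$.

**Lemma 6.1.** *In this setting, suppose that $E$ preserves orientation. Let $\hat\Sigma\subset\tilde Z/E$ be a closed connected oriented separating surface. Let $\deg\colon H_2(E)\to\mathbb Z$ be a homomorphism with $\deg[\hat\Sigma]\ne0$. Then $E$ contains a closed orientable surface group $S$ with $\deg[S]\ne0$ and $-\chi(S)\le-\chi(E)$.*

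*Proof.* Choose a compact codimension-zero submanifold $Q\subset\tilde Z/E$ whose interior contains $L/E$ and $\hat\Sigma$, and whose complementary components all have noncompact closure. By one-endedness, each component of $(\tilde Z-L)/E$ contains at most one complementary component of $Q$.

Up to sign, $\hat\Sigma$ is homologous to the part of $\partial Q$ on either side of it. So on each side some component of $\partial Q$ has nonzero degree. These two surfaces lie in different components of $(\tilde Z-L)/E$.

We thus obtain components $U_+,U_-$ of $\tilde Z-L$ in different $E$-orbits, whose stabilisers $S_+,S_-$ carry classes of nonzero degree. In particular $S_\pm$ are orientable and $\deg[S_\pm]\ne0$.

If $S_+$ and $S_-$ are not conjugate, then $-\chi(S_+)-\chi(S_-)\le-2\chi(E)$, and one of them is the required group.

Otherwise, translate $U_-$ so that $S_+=S_-=S$. The sets $U_\pm/S\subset\tilde Z/S$ are disjoint and have noncompact closures. Their frontiers are compact, because the components of $\tilde Z-L$ form a locally finite $E$-invariant family and $L/E$ is compact. Since $H^1_c(\tilde Z/S)\cong H_2(S)\cong\mathbb Z$, the manifold $\tilde Z/S$ has at most two ends. Hence $L/S$ is compact, and $S$ has finite index in $E$. So the torsion-free group $E$ is itself a closed surface group. It carries a class of nonzero degree, and we may take $E$ as the required group. ∎

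**Proposition 6.2.** *The longitude $\ell$ is a product of at most $(\delta+1)/2$ commutators in $N$.*

*Proof.* **Step 1: a subgroup $C$ with $b(C)=\delta$.** Lift a Seifert surface $\Sigma$ to $X_\infty$, so that $X_\infty=X_-\cup_\Sigma X_+$. Put the base point on $\partial\Sigma$. Let $C_0$ and $N_\pm$ be the images in $N$ of $\pi_1\Sigma$ and $\pi_1X_\pm$.

Since $H_1(X_\Gamma)=0$, the graph dual to the preimage of $\Sigma$ under $X_\Gamma\to X_\infty$ is a tree. Hence $N=N_-*_{C_0}N_+$.

Proposition 5.1 gives finitely generated groups $C_\pm$, with $C_0\le C_\pm\le N_\pm$, for which $H_1(C_\pm;D)\to H_1(N_\pm;D)$ is injective. Put
$$C=\langle C_-,C_+\rangle=C_-*_{C_0}C_+ .$$
By Mayer–Vietoris,
$$H_1(C;D)=\operatorname{coker}\big(H_1(C_0;D)\to H_1(C_-;D)\oplus H_1(C_+;D)\big),$$
and likewise for $N$. So $H_1(C;D)$ injects into $H_1(N;D)$. Since $\ell\in[C_0,C_0]$, Proposition 3.3(b) gives $b(C)=\delta$.

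No proper free factor of $C$ contains $\ell$. Indeed, suppose $C=C_1*C_2$ with $\ell\in C_1$ and $C_2\ne1$. Retracting onto $C_1$ shows that $\ell\in[C_1,C_1]$. Then $b(C)=b(C_1)+b(C_2)+1>\delta$ by Proposition 3.3(b), a contradiction.

**Step 2: closing up.** Let $F$ be a compact oriented surface with one boundary component and with
$$q:=-\chi(F)>\delta.$$
Form the closed orientable manifold $Z=X\cup(F\times S^1)$, identifying $\partial F$ with $\ell$ and the $S^1$ factor with $\mu$. Let $\tilde Z$ be its regular cover with deck group
$$\Pi=\Gamma*_{\mathbb Z^2}(\pi_1F\times\mathbb Z).$$
This cover is a tree of acyclic manifolds glued along planes, so it is acyclic.

Both $C$ and $\pi_1F$ meet $\mathbb Z^2$ exactly in $\langle\ell\rangle$. They therefore generate the subgroup
$$E=C*_{\langle\ell\rangle}\pi_1F\le\Pi.$$
By Lemma 4.1(c), $E$ is of type FP and $-\chi(E)=\delta+q$. Also $\operatorname{cd}E\le2$.

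Let $BE=BC\cup F$ be the aspherical complex obtained by attaching $F$ along $\ell$. Define $\deg$ to be the map
$$H_2(BE)\to H_2(BE,BC)=H_2(F,\partial F)=\mathbb Z.$$

The manifold $\tilde Z/E$ covers $Z_\infty=X_\infty\cup(F\times\mathbb R)$. The closed surface $\Sigma\cup F\subset Z_\infty$ lifts homeomorphically to a surface $\hat\Sigma\subset\tilde Z/E$ through the base point, and $\deg[\hat\Sigma]=\pm1$. In particular $\operatorname{cd}E=2$.

Each element of $C_-$, $C_+$ or $\pi_1F$ is represented by a loop in $Z_\infty$ that can be freely homotoped off $\Sigma\cup F$. The based lifts of these loops are closed, and they generate $H_1(\tilde Z/E)=H_1(E)$. So $\hat\Sigma$ has intersection number zero with every loop, and it separates.

**Step 3: $E$ is one-ended.** The group $E$ is torsion-free and not cyclic. By Stallings' theorem, it suffices to exclude a nontrivial free product decomposition $E=E_1*E_2$.

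Given one, we have $H_2(E)=H_2(E_1)\oplus H_2(E_2)$, so we may assume that $\deg$ is nonzero on $H_2(E_1)$. In the cover of $BE$ with group $E_1$, some component of the preimage of $F$ must then be compact. Thus $E_1$ contains a finite-index subgroup of a conjugate of $\pi_1F$. Free factors are malnormal, so $E_1$ contains that whole conjugate.

After conjugating the decomposition, we have $\pi_1F\le E_1$. By Kurosh's theorem, $C\cap E_1$ is a free factor of $C$, and it contains $\ell$. Step 1 gives $C\le E_1$. Hence $E=E_1$, a contradiction.

**Step 4: removing $F$.** By Lemma 6.1 there is a $\pi_1$-injective map $S\to BE$ from a closed orientable surface, with
$$\deg[S]\ne0,\qquad -\chi(S)\le\delta+q<2q.$$
Make this map transverse to the circle separating $F$ from $BC$, with as few preimage curves as possible. The spaces involved are aspherical and the circle is $\pi_1$-injective, so no preimage curve bounds a disc. The pieces of $S$ are therefore $\pi_1$-injective and have $\chi\le0$.

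By Nielsen's theorem [He, Theorem 13.1], each piece lying over $F$ is either homotopic, as a map of pairs, to a covering of $F$, or is an annulus homotopic into $\partial F$. Minimality excludes such annuli.

There is at least one piece over $F$, because $\deg[S]\neq0$. The total covering degree is less than $2$, because $-\chi(S)<2q$. So there is exactly one such piece, and its covering degree is one.

The complementary piece $S'$ thus has one boundary component. It maps to $BC$ with boundary $\ell^{\pm1}$, and
$$2\operatorname{genus}(S')-1=-\chi(S)-q\le\delta .$$
This proves the proposition. ∎

## 7. Passing to a Seifert surface

**Lemma 7.1.** *The commutator length of $\ell$ in $N$ equals $g_\omega(K)$.*

*Proof.* Surgery on a system of curves realising $g_\omega$ expresses $\ell$ as a product of $g_\omega$ commutators in $N$.

Conversely, let $S\to BN$ be a map from a compact oriented surface of genus $h$ whose single boundary component maps to $\ell$. Let $\Sigma\subset X_\infty$ be a lifted Seifert surface. Since $H_2(N)=0$, the closed surface $\Sigma\cup-S$ is null-homologous in some finitely generated subgroup $H\le N$ that contains the image of its fundamental group.

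We first enlarge $\Sigma$. Let $Y\subset X_\infty$ be the region between $\Sigma$ and one of its two adjacent translates. Build $Y$ from $\Sigma\times I$ using only 1-handles and 2-handles. The middle level $\Sigma_1$ projects to a Seifert surface, and $\pi_1\Sigma_1\to\pi_1Y$ is onto. Slide the boundary of $\Sigma_1$ back to $\partial\Sigma$ along $\partial X_\infty$.

The image of $\pi_1\Sigma_1$ contains both the image of $\pi_1\Sigma$ and its conjugate by $\mu^{\pm1}$, where the sign depends on the side chosen. Moreover, $\Sigma$ and $\Sigma_1$ cobound a compression body whose fundamental group is a quotient of $\pi_1\Sigma_1$.

Repeat this construction on alternate sides. The conjugates of $\pi_1Y$ by powers of $\mu$ generate $G'$. So we eventually obtain a Seifert surface $\Sigma'$ such that the image $H'$ of $\pi_1\Sigma'$ in $N$ contains $H$. The compression bodies show that $\Sigma'\cup-S$ is null-homologous in $H'$.

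Oriented bordism equals homology in dimension $2$. Hence $\Sigma'\cup-S$ bounds a compact connected oriented 3-manifold over $BH'$. View this manifold as a relative cobordism from $\Sigma'$ to $S$, built from 1-handles followed by 2-handles.

Since $\pi_1\Sigma'\to H'$ is onto, we may slide the feet of the 1-handles so that they lie in a small disc and each new generator maps trivially to $H'$. The middle level is then identified with the Seifert surface $\Sigma''$ obtained from $\Sigma'$ by adding trivial tubes in a small ball. This identification respects the homomorphisms to $N$.

The attaching circles of the 2-handles are disjoint simple closed curves on $\Sigma''$. They are trivial in $N$, so they lie in $G^{(\omega)}$. Surgery on them gives the connected surface $S$. Hence their complement is connected, and there are $\operatorname{genus}(\Sigma'')-h$ of them. Thus $g_\omega\le h$. ∎

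*Proof of Theorem A.* Part (1) follows from Proposition 3.3(a), and part (3) is Lemma 7.1. For large $n$, Lemma 3.1, Proposition 6.2 and Lemma 7.1 give
$$\delta+1=\delta_n+1\le2g_n\le2g_\omega\le\delta+1.$$
This proves part (2). ∎

*Proof of Corollary C.* The equivalence follows from Theorem A(2). If $G$ has no nontrivial perfect subgroup, then $G^{(\omega)}=1$ by Theorem B. By (F2) and [FL, Theorem 0.2], we then have $\delta=b_1^{(2)}(G')=2g(K)-1$. Now apply Lemma 3.1. ∎

## References

- [Co] T. D. Cochran, *Noncommutative knot theory*, Algebr. Geom. Topol. 4 (2004), 347–398.
- [Cn] P. M. Cohn, *Free Rings and their Relations*, 2nd ed., Academic Press, 1985.
- [EL] B. Eckmann and P. Linnell, *Poincaré duality groups of dimension two, II*, Comment. Math. Helv. 58 (1983).
- [EM] B. Eckmann and H. Müller, *Poincaré duality groups of dimension two*, Comment. Math. Helv. 55 (1980).
- [Fr] S. Friedl, *Reidemeister torsion, the Thurston norm and Harvey's invariants*, Pacific J. Math. 230 (2007).
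- [FK] S. Friedl and T. Kim, *The parity of the Cochran–Harvey invariants of 3-manifolds*, Trans. Amer. Math. Soc. 360 (2008); arXiv:math/0510475.
- [FL] S. Friedl and W. Lück, *$L^2$-Euler characteristics and the Thurston norm*, Proc. London Math. Soc. 118 (2019); arXiv:1609.07805.
- [Gr] J. Gräter, *Free division rings of fractions of crossed products of groups with Conradian left-orders*, Forum Math. 32 (2020).
- [Ha1] S. Harvey, *Higher-order polynomial invariants of 3-manifolds giving lower bounds for the Thurston norm*, Topology 44 (2005).
- [Ha2] S. Harvey, *Monotonicity of degrees of generalized Alexander polynomials of groups and 3-manifolds*, Math. Proc. Cambridge Philos. Soc. 140 (2006).
- [He] J. Hempel, *3-Manifolds*, Ann. of Math. Studies 86, Princeton, 1976.
- [Hu] I. Hughes, *Division rings of fractions for group rings*, Comm. Pure Appl. Math. 23 (1970).
- [J1] A. Jaikin-Zapirain, *The universality of Hughes-free division rings*, Selecta Math. 27 (2021).
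- [J2] A. Jaikin-Zapirain, *Free groups are $L^2$-subgroup rigid*, preprint, 2024.
- [JKS] A. Jaikin-Zapirain, M. Kudlinska and P. Sánchez-Peralta, *Thurston norm, polytopes and splitting complexity*, arXiv:2606.31774.
- [JL] A. Jaikin-Zapirain and M. Linton, *On the coherence of one-relator groups and their group algebras*, Ann. of Math. 201 (2025).
- [JLA] A. Jaikin-Zapirain and D. López-Álvarez, *The strong Atiyah and Lück approximation conjectures for one-relator groups*, Math. Ann. 376 (2020).
- [KK] M. Kapovich and B. Kleiner, *Coarse Alexander duality and duality groups*, J. Differential Geom. 69 (2005); arXiv:math/9911003.
- [Li] M. Linton, *Residually rationally solvable one-relator groups*, arXiv:2407.09272.
- [Ma] P. Malcolmson, *Determining homomorphisms to skew fields*, J. Algebra 64 (1980).
- [Mi] J. Milnor, *Infinite cyclic coverings*, in Conference on the Topology of Manifolds, Prindle, Weber & Schmidt, 1968.
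- [SP] P. Sánchez-Peralta, *Simon's knot genus problem and Lewin 3-manifold groups*, arXiv:2603.26580.
- [St] R. Strebel, *Homological methods applied to the derived series of groups*, Comment. Math. Helv. 49 (1974), 302–332.
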